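\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumitem}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\td}[1]{\widetilde{#1}}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\title[Collapsing $3$-manifolds with a lower Ricci bound]{Collapsing of 3 dimensional manifolds with a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every Gromov--Hausdorff limit of $3$-manifolds with Ricci curvature bounded below is a topological manifold, possibly with boundary. No lower volume bound is assumed. If orientable $3$-manifolds collapse in this way to a closed surface, then they are eventually Seifert fibered over it, and they are circle bundles if the surface is Riemannian. The main step is to show that over an interior point of a $2$ dimensional limit the collapse disappears in a local covering.
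\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the collapse of $3$-manifolds whose Ricci curvature is bounded below. Our result, which is stated precisely later in this introduction, can be summarized as follows:

\begin{quote}
\textit{A limit of complete $3$-manifolds with $\Ric \geq -2$ is always a topological manifold, possibly with boundary. \\
If the manifolds are orientable and the limit is a closed surface, then the collapse takes place along a Seifert fibration.}
\end{quote}

Under a lower bound on the \emph{sectional} curvature, collapse is well understood. Yamaguchi \cite{Yam} showed that manifolds which collapse to a closed Riemannian manifold fiber over it. Shioya and Yamaguchi \cite{SY} described the $3$ dimensional case for singular limits as well.

Under a lower \emph{Ricci} bound, both statements of our result fail in higher dimensions. Anderson \cite{And} gave counterexamples to the fibration theorem in all dimensions $n \geq 4$. Answering a question from \cite{Nab}, Hupp, Naber and Wang \cite{HNW} constructed collapsed limits of $6$-manifolds in which no open subset is a manifold. Zhou \cite{Zho} obtained such limits from $5$-manifolds.

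In dimension $3$, the manifold structure of \emph{noncollapsed} limits was conjectured by Anderson, Cheeger, Colding and Tian. It was established by Simon, Hochard and Simon--Topping (\cite{Sim}, \cite{Hoc}, \cite{ST2}). Limits of dimension $1$ are also understood (\cite{Hon}, \cite{Chen}, \cite{KL}). For collapse to dimension $2$, the results known to us need additional hypotheses. Bru\`e, Naber and Semola \cite{BNS} treated the case in which the manifolds are tori. The fibration and smoothing theorems of \cite{Hua}, \cite{HKRX} and \cite{HW} assume that local coverings are noncollapsed, or that local Betti numbers are maximal. To our knowledge, the general case has remained open. It is not a formal consequence of the theory for sectional curvature: for instance, Petrunin's bound on the integral of the scalar curvature \cite{Pet} fails for $3$-manifolds of positive Ricci curvature, by recent examples of Hao--Zhu \cite{HZ} and Xu \cite{Xu}.

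Our precise result is the following.

\begin{Theorem} \label{Thm:main}
Let $(M_i, g_i, p_i)$ be complete, connected Riemannian $3$-manifolds with $\Ric \geq -2$ which converge to $(X,p)$ in the pointed Gromov--Hausdorff sense.
\begin{enumerate}[label=(\alph*)]
\item $X$ is a topological manifold of dimension at most $3$, possibly with boundary.
\end{enumerate}
Suppose in addition that the $M_i$ are orientable and that $\dim X = 2$.
\begin{enumerate}[label=(\alph*), start=2]
\item If $x_i \in M_i$ converge to a point $x \in X \setminus \partial X$, then there are $r, v > 0$ such that for large $i$
\[ \vol B(\td{x}_i, r/2) \geq v. \]
Here $\td{x}_i$ is a lift of $x_i$ to the universal cover of $B(x_i, r)$.
\item If $X$ is compact and $\partial X = \emptyset$, then for large $i$ the manifold $M_i$ is a Seifert fibered space over $X$. If moreover $X$ is a Riemannian surface, then $M_i$ is a circle bundle over $X$.
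\end{enumerate}
\end{Theorem}

Part (b) is false at boundary points, as the product of $\IR$ with a very thin cigar shows. We do not describe the topology of $M_i$ over $\partial X$, or over limits of dimension $1$.

The proof builds on an idea from Bamler's work on the long-time behavior of Ricci flow \cite[Lemma 7.1, Proposition 4.2]{Bam}. A region which collapses along \emph{incompressible} circles becomes noncollapsed in a covering, and there the curvature estimates for noncollapsed Ricci flows apply. In \cite{Bam} the circles are provided by the collapsing theory for sectional curvature, and a topological hypothesis makes them incompressible. We have neither, so we argue in the opposite order.

Here is an outline. Near a surface point of $X$ we pull back a compactly supported area form to $M_i$. If the pullback had a compactly supported primitive, then $M_i$ would locally have a covering which looks like a helicoid, and this would violate volume comparison. So the pullback is nonzero in $H^2_c$. In dimension $3$ this group is dual to $H^1$, and we obtain a short loop of infinite order without knowing that there is a fibration. Unwrapping this loop shows that $X$ is a surface near each regular point. A planarity argument extends this to all points. Finally, we apply the estimates of Simon and Topping in the local coverings. The Ricci flow then turns the Ricci bound into a sectional curvature bound, without changing the topology of the limit.

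Section \ref{sec:limits} collects known facts about limit spaces. The short loops are constructed in section \ref{sec:incompressible} and unwrapped in section \ref{sec:unwrap}. Section \ref{sec:topology} determines the topology of $2$ dimensional limits, and section \ref{sec:RF} contains the Ricci flow estimate. Theorem \ref{Thm:main} is proved in section \ref{sec:proof}.

\section{Ricci limit spaces} \label{sec:limits}
By a \emph{Ricci limit space} we mean a pointed limit $(X,p)$ of complete, connected $3$-manifolds $(M_i,p_i)$ with $\Ric \geq -2$. We call it \emph{collapsed} if $\vol B(p_i,1) \to 0$. Let $D_s \subset \IR^2$ be the open disk of radius $s$ around the origin. For a point $z$ of a proper length space set
\[ e(z,s) = s^{-1} d_{GH} \big( (\ov{B}(z,s), z), (\ov{D}_s, 0) \big). \]
This quantity is continuous in $s$ and under pointed convergence. We denote by $\RR \subset X$ the set of points at which every tangent cone is $\IR^2$. So $e(z,s) \to 0$ as $s \to 0$ for $z \in \RR$.

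\begin{Proposition} \label{Prop:structure}
Let $X$ be a Ricci limit space.
\begin{enumerate}[label=(\alph*)]
\item If $X$ is not collapsed, then it is a topological $3$-manifold \textup{(\cite{ST2})}.
\item If $X$ is collapsed, then its Hausdorff dimension is at most $2$ \textup{(\cite[Theorem 3.1]{CC2})}. In this case one of the following holds \textup{(\cite[Theorems 1.18, 1.20]{CN}, \cite{Chen}, \cite{KL})}:
\begin{enumerate}[label=(\arabic*)]
\item $X$ is a point or a $1$-manifold, possibly with boundary.
\item There is a measure $\nu$ of full support on $X$ such that $\RR$ has full measure and $\nu \times \nu$-almost every pair of points is joined by a minimizing geodesic in $\RR$.
\end{enumerate}
\item For all $x \in X$ and $R > 0$ there is an $r > 0$ such that every loop in $B(x,r)$ is contractible in $B(x,R)$ \textup{(\cite{Wan})}.
\end{enumerate}
\end{Proposition}

Coverings of balls are incomplete, so we need the following results in their local form. Note that if $U \supset B(q,R)$ is an open subset of a complete manifold, then in any covering of $U$ the balls of radius less than $R$ around a lift of $q$ are relatively compact. Hence Bishop--Gromov comparison applies to them.

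\begin{Proposition} \label{Prop:local}
Let $(N_i,q_i)$ be connected Riemannian $3$-manifolds with $\Ric \geq -\varepsilon_i$, where $\varepsilon_i \to 0$. Assume that $B(q_i,R_i)$ is relatively compact for some $R_i \to \infty$, and let $\Gamma_i$ be discrete groups of isometries of $N_i$. Then a subsequence of $(N_i,q_i,\Gamma_i)$ converges equivariantly to a triple $(Y,q,G)$. Here $Y$ is a proper length space of Hausdorff dimension at most $3$ and $G$ is a closed group of isometries. Moreover:
\begin{enumerate}[label=(\alph*)]
\item $N_i/\Gamma_i$ converges to $Y/G$ \textup{(\cite[section 3]{FY})}.
\item Every line in $Y$ splits off isometrically \textup{(\cite{CC1})}.
\item $Y = \IR^3$ if and only if $\vol B(q_i,s) \to \frac43 \pi s^3$ for all $s > 0$ \textup{(\cite{Col}, \cite{CC1})}.
\end{enumerate}
\end{Proposition}

Lastly, we recall the intrinsic Reifenberg theorem \cite[Appendix 1]{CC2}.

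\begin{Proposition} \label{Prop:Reifenberg}
There is an $\varepsilon_* > 0$ with the following property. If $X$ is a proper length space and $e(z,s) \leq \varepsilon_*$ for all $z \in B(x,r)$ and $s \leq r$, then $x$ has an open neighborhood homeomorphic to $\IR^2$.
\end{Proposition}

\section{Incompressibility of the collapsed direction} \label{sec:incompressible}
The first lemma is a variant of the packing argument which Gromov used to bound the first Betti number \cite{Gro}.

\begin{Lemma} \label{Lem:packing}
For every $0 < \theta < 1$ there is a $0 < \delta < \frac1{10}$ such that the following holds.

Let $M$ be a complete $3$-manifold with $\Ric \geq -2$, let $p \in M$ and $0 < \rho \leq 1$. Let $\alpha$ be a closed $1$-form on $B(p,10\rho)$ which is exact on $B(q,\theta\rho)$ for some $q \in B(p,\rho)$. Then $\int_\sigma \alpha = 0$ for every loop $\sigma \subset B(p,\rho)$ of length at most $\delta\rho$.
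\end{Lemma}
\begin{proof}
By rescaling we may assume that $\rho = 1$. Consider the covering of $B(p,10)$ which corresponds to the kernel of the period homomorphism of $\alpha$. Its deck group is a subgroup of $\IR$.

Suppose that $\sigma$ is based at $z$ and has nonzero period. Then it defines a deck transformation $\gamma$ of infinite order with $d(\hat z, \gamma \hat z) \leq \delta$, where $\hat z$ is a lift of $z$. Choose a lift $\hat q$ of $q$ with $d(\hat z, \hat q) < 2$. The covering is trivial over $B(q,\theta)$, so the balls $B(\gamma^j \hat q, \theta)$, $j \in \IZ$, are pairwise disjoint. For $0 \leq j \leq \delta^{-1}$ they lie in $B(\hat z, 4) \subset B(\hat q, 6)$. Hence
\[ \delta^{-1} \vol B(\hat q, \theta) \leq \vol B(\hat q, 6) \leq C(\theta) \vol B(\hat q, \theta). \]
This is impossible for small $\delta$.
\end{proof}

The next proposition is the main new ingredient of the paper.

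\begin{Proposition} \label{Prop:loops}
Let $M_i$ be complete, oriented $3$-manifolds with $\Ric \geq -2$ and assume that $(M_i,x_i) \to (X,x)$. Suppose that $x$ has an open neighborhood homeomorphic to $\IR^2$. Then there is an $r > 0$, depending only on $(X,x)$, such that the following holds.

If $y_i \in M_i$ converge to a point $y \in B(x,r/2)$, then for large $i$ there are loops $\sigma_i$ based at $y_i$, with lengths $\ell(\sigma_i) \to 0$, which have infinite order in $\pi_1(B(x_i,r))$.
\end{Proposition}
\begin{proof}
Let $\Phi$ be a homeomorphism from an open neighborhood of $x$ onto $\IR^2$ with $\Phi(x) = 0$. Choose $\rho \leq 1$ such that $\ov{B}(x,12\rho)$ lies in its domain. After composing $\Phi$ with a dilation, we have $\Phi^{-1}(\ov{D}_4) \subset B(x,\rho/2)$. Choose $r$ such that $B(x,2r) \subset \Phi^{-1}(D_1)$.

Let $h_i : B(x_i,11\rho) \to B(x,12\rho)$ be maps which realize the Gromov--Hausdorff convergence. Since $\Phi$ is uniformly continuous on $\ov{B}(x,12\rho)$, fine partitions of unity yield smooth maps
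\[ u_i : B(x_i,10\rho) \longrightarrow \IR^2 \qquad \text{with} \qquad \sup |u_i - \Phi \circ h_i| \longrightarrow 0. \]
Set $W_i = u_i^{-1}(D_2)$. For large $i$ we have
\[ B(x_i,r) \subset W_i \subset B(x_i,\rho). \]
In particular, the preimage under $u_i$ of a compact subset of $D_2$ is compact.

Fix $0 < s < r/4$. Let $\omega$ be a $2$-form on $\IR^2$ with $\int \omega = 1$ and with compact support in $\Phi(B(y,s/2)) \subset D_1$. For large $i$, the closed form $u_i^*\omega$ has compact support in $B(y_i,s) \subset B(x_i,r)$.

\medskip
\noindent\emph{Claim. For large $i$, the class of $u_i^*\omega$ in $H^2_c(W_i;\IR)$ is nonzero.}

\medskip
Write $\omega = d\lambda$, where $\lambda$ agrees with the angular form $\frac1{2\pi} d\varphi$ outside $D_1$. Suppose that for arbitrarily large $i$ we have $u_i^*\omega = d\beta_i$, where $\beta_i$ has compact support in $W_i$. Then
\[ \alpha_i = u_i^*\lambda - \beta_i \]
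is a closed $1$-form on $B(x_i,10\rho)$, and
\begin{equation} \label{eq:angular}
\alpha_i = \tfrac1{2\pi} u_i^* d\varphi \qquad \text{on} \quad \{ |u_i| > 2 \}.
\end{equation}
Let $q = \Phi^{-1}(3,0)$ and $q_i \to q$. There is a $\theta \in (0,1)$, independent of $i$, such that for large $i$ the map $u_i$ sends $B(q_i,\theta\rho)$ into the open unit disk around $(3,0)$. By (\ref{eq:angular}), $\alpha_i$ is exact on this ball. So by Lemma \ref{Lem:packing} there is a $\delta > 0$, independent of $i$, such that $\alpha_i$ has zero period on all loops in $B(x_i,\rho)$ of length at most $\delta\rho$.

Now fix a triangulation of $\ov{D}_3$ whose triangles have preimages under $\Phi$ of diameter less than $\mu$, where $\mu < \delta\rho/10$. For each vertex $a$ choose points of $M_i$ which converge to $\Phi^{-1}(a)$, and join the points belonging to adjacent vertices by minimizing geodesics. For large $i$, every triangle gives a loop in $B(x_i,\rho)$ of length less than $\delta\rho$. Summing over all triangles, we find that $\alpha_i$ has zero period on the loop $c_i$ which corresponds to $\partial D_3$.

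On the other hand, choose $\mu$ small and the edges on $\partial D_3$ short. By the uniform continuity of $\Phi$, for large $i$ the curve $u_i \circ c_i$ then stays at distance less than $1$ from a parameterization of $\partial D_3$. So it lies outside $\ov{D}_2$ and winds once around the origin. By (\ref{eq:angular}) the period of $\alpha_i$ on $c_i$ is $\pm 1$. This contradiction proves the claim.

\medskip
Since $W_i$ is an oriented $3$-manifold, Poincar\'e duality provides a closed $1$-form $\eta_i$ on $W_i$ with
\[ \int_{W_i} \eta_i \wedge u_i^*\omega \neq 0. \]
By Stokes' theorem, $\eta_i$ is not exact on $B(y_i,s)$. The group $\pi_1(B(y_i,s),y_i)$ is generated by loops of length less than $3s$, as one sees by subdividing a loop and joining the division points to $y_i$. So $\eta_i$ has nonzero period on one of these loops. This loop has infinite order in $\pi_1(B(x_i,r))$, because $\eta_i$ is defined on all of $B(x_i,r)$. Since $s$ was arbitrary, a diagonal argument finishes the proof.
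\end{proof}

In dimension $n$ the same argument produces a nonzero class in $H^{n-2}$. This is the point at which we use $n = 3$.

\section{Unwrapping the collapse} \label{sec:unwrap}
We now show that the loops from the previous section account for the whole collapse. The following lemma takes the place of \cite[Lemma 7.1]{Bam}. It is a simple case of the relation between local fundamental groups and noncollapsed coverings found by Naber and Zhang \cite{NZ}. We include the proof.

\begin{Lemma} \label{Lem:unwrap}
Let $M_i$ be complete $3$-manifolds with $\Ric \geq -\varepsilon_i$, $\varepsilon_i \to 0$, such that $(M_i,q_i) \to (\IR^2,0)$. Let $U_i \supset B(q_i,R_i)$ be connected open sets, where $R_i \to \infty$. Assume that there are loops $\sigma_i$ at $q_i$, with $\ell(\sigma_i) \to 0$, which have infinite order in $\pi_1(U_i)$. Then the universal covers $(\td{U}_i,\td{q}_i)$ converge to $(\IR^3,0)$.
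\end{Lemma}
\begin{proof}
Let $(Y,\td{q},G)$ be a subsequential limit of $(\td{U}_i,\td{q}_i,\pi_1(U_i))$. Then $Y/G = \IR^2$. The coordinate axes of $\IR^2$ lift to lines through $\td{q}$. Each component of the quotient map $Y \to \IR^2$ is $1$-Lipschitz and restricts to the arclength parameter on the corresponding line. It therefore agrees with the coordinate of the splitting induced by this line. So $Y = \IR^2 \times Z$, and the orbits of $G$ are the sets $\{a\} \times Z$. In particular, $Z$ is homogeneous.

Let $\gamma_i$ be the deck transformation given by $\sigma_i$, and fix $L > 0$. For large $i$, only finitely many of the points $\gamma_i^j \td{q}_i$ lie in the compact ball $\ov{B}(\td{q}_i,L)$. Consecutive points have distance at most $\ell(\sigma_i)$. So one of them has distance between $L$ and $L + \ell(\sigma_i)$ from $\td{q}_i$. It follows that the orbit of $\td{q}$ is unbounded, and hence so is $Z$.

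An unbounded, homogeneous, proper length space contains a line. Thus $Y$ splits off $\IR^3$. As its Hausdorff dimension is at most $3$, we get $Y = \IR^3$.
\end{proof}

In the covering, almost Euclidean volume passes to all smaller scales. This leads to an $\varepsilon$-regularity theorem for the collapsed limit.

\begin{Proposition} \label{Prop:epsreg}
For every $\varepsilon > 0$ there is a $\delta > 0$ such that the following holds.

Let $X$ be a collapsed Ricci limit space of oriented manifolds, $x \in X$ and $r \leq \delta$. If $e(x,r/\delta) \leq \delta^2$, then $e(z,s) < \varepsilon$ for all $z \in B(x,r)$ and $s \leq r$.
\end{Proposition}
\begin{proof}
The Hausdorff measure is continuous under convergence of Alexandrov spaces \cite[section 10]{BGP}. So we may assume that $\varepsilon$ is small enough that, in every nonnegatively curved Alexandrov space of dimension at most $2$,
\begin{equation} \label{eq:area}
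 e(z,s) \leq \varepsilon \qquad \Longrightarrow \qquad \area B(z,s) \geq \tfrac34 \pi s^2.
\end{equation}

Suppose that there are counterexamples $X_j$ for a sequence $\delta_j \to 0$, and rescale them so that $r = 1$. Then there are points $z_j$ with $(X_j,z_j) \to (\IR^2,0)$ and $e(z_j,s) \geq \varepsilon$ for some $s \leq 1$. Let $s_j \leq 1$ be the largest such $s$. Then $s_j \to 0$, and for large $j$
\begin{equation} \label{eq:critical}
 e(z_j,s_j) = \varepsilon, \qquad e(z_j,s) \leq \varepsilon \quad \text{for} \quad s \in [s_j,1].
\end{equation}
From the sequence which converges to $(X_j,z_j)$ choose a manifold $(M_j,q_j)$ such that $B(q_j,j)$ is $s_j/j$-close to $B(z_j,j)$ and $\vol B(q_j,s_j) < s_j^3/j$. Then $\Ric \geq -2\delta_j^2$ on $M_j$, and $(M_j,q_j) \to (\IR^2,0)$.

We apply Proposition \ref{Prop:loops} to fixed rescalings of this sequence and use a diagonal argument. This gives radii $R_j \to \infty$ and loops at $q_j$ whose lengths go to $0$ and which have infinite order in $\pi_1(U_j)$, where $U_j = B(q_j,R_j)$. By Lemma \ref{Lem:unwrap} and Proposition \ref{Prop:local}(c), we have $\vol B(\td{q}_j,1) \to \frac43\pi$ in $\td{U}_j$. By Bishop--Gromov comparison,
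\[ s^{-3} \vol B(\td{q}_j,s) \longrightarrow \tfrac43 \pi \qquad \text{uniformly for} \quad s \in (0,1]. \]
So the rescaled coverings $(s_j^{-1}\td{U}_j, \td{q}_j)$ converge to $\IR^3$ as well.

After passing to a subsequence, $(s_j^{-1}M_j,q_j)$ and $(s_j^{-1}X_j,z_j)$ therefore converge to a space $(X_\infty,z_\infty)$ of the form $\IR^3/G$, where $G$ is a closed group of isometries. This is an Alexandrov space of nonnegative curvature. By Proposition \ref{Prop:structure}(b) it has dimension at most $2$, so $G$ is not discrete. From (\ref{eq:area}) and (\ref{eq:critical}) we obtain
\begin{equation} \label{eq:limit}
 e(z_\infty,1) = \varepsilon, \qquad \area B(z_\infty,s) \geq \tfrac34 \pi s^2 \quad \text{for all} \quad s \geq 1.
\end{equation}

For every closed subgroup $H \subset G$, the projection $\IR^3/H \to X_\infty$ is $1$-Lipschitz and maps balls onto balls. So the area bound in (\ref{eq:limit}) also holds in $\IR^3/H$. The quotient of $\IR^3$ by the rotations around an axis is a half plane. The quotient by a one-parameter group of screw motions with nontrivial rotational part is a surface of linear area growth. Both are excluded. Hence the identity component $G_0$ consists of translations, and by the area bound $\dim G_0 = 1$.

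Thus $X_\infty$ is the quotient of the plane $\IR^3/G_0$ by a group of isometries. If this group acted nontrivially, then we would have $\area B(z_\infty,s) \leq (\frac12 + o(1))\pi s^2$ as $s \to \infty$. So $X_\infty = \IR^2$, which contradicts $e(z_\infty,1) = \varepsilon$.
\end{proof}

\section{Topology of $2$ dimensional limits} \label{sec:topology}
We will use the following classical facts. A \emph{Peano continuum} is a compact, connected, locally connected metric space. Every continuous image of $[0,1]$ in a metric space is a Peano continuum.
\begin{enumerate}[label=(T\arabic*)]
\item Every continuous map from one of the graphs $K_5$, $K_{3,3}$ to the plane sends some two disjoint edges to intersecting sets (van Kampen, Hanani, Tutte; see \cite{Tut}).
\item A Peano continuum without cut points embeds in $S^2$ if it contains no homeomorphic copy of $K_5$ or $K_{3,3}$ (\cite{Cla}, see also \cite{Tho}).
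\item If a connected subset of a Peano continuum $P$ has more than one point and no cut point of its own, then it lies in a Peano continuum $C \subset P$ without cut points \cite[Chapter IV]{Why}.
\item Let $C \subset S^2$ be a Peano continuum with more than one point and without cut points. Then each component of $S^2 \setminus C$ is bounded by a simple closed curve, and for each $\mu > 0$ only finitely many components have diameter larger than $\mu$ \cite[Chapter VI]{Why}.
\end{enumerate}

\begin{Proposition} \label{Prop:surface}
Let $X$ be a collapsed Ricci limit space of oriented manifolds which is of type \textup{(2)} in Proposition \ref{Prop:structure}(b). Then $X$ is a topological surface, possibly with boundary.
\end{Proposition}
\begin{proof}
Let $U \subset X$ be the set of points which have an open neighborhood homeomorphic to $\IR^2$. By Propositions \ref{Prop:epsreg} and \ref{Prop:Reifenberg} we have $\RR \subset U$. So $U$ is open and dense.

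\medskip
\noindent\emph{Step 1: $X \setminus U$ does not separate locally.}
Two points of $U \cap B(z,s)$ have small connected neighborhoods in $U \cap B(z,s)$. These have positive measure, so they contain two points which are joined by a minimizing geodesic in $\RR$. Hence any two points of $U \cap B(z,s)$ can be joined by a path in $U \cap B(z,3s)$.

By subdivision, it follows that every continuous map from a finite graph to $X$ is a uniform limit of maps into $U$. Vertices which are already mapped into $U$ can be kept fixed. In particular, if $V \subset X$ is open and connected, then $V \cap U$ is a connected surface. It stays connected when a point is removed, and it is dense in $V$. Therefore
\begin{equation} \label{eq:nocut}
 \text{no connected open subset of $X$ has a cut point.}
\end{equation}

\medskip
\noindent\emph{Step 2: Small balls contain no Kuratowski graph.}
Fix $x \in X$. By Proposition \ref{Prop:structure}(c) there is an $r > 0$ such that all loops in $B(x,r)$ are contractible in $X$. Suppose that $K_5$ or $K_{3,3}$ embeds in $B(x,r)$. By Step 1 there is a map of this graph into $U \cap B(x,r)$ under which disjoint edges have disjoint images. Its image lies in a compact, connected subsurface $F \subset U \cap B(x,r)$. By (T1), $F$ does not embed in the plane, and it is not a sphere. So its interior contains a simple closed curve $c$ and a loop $c'$ which crosses $c$ exactly once.

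By excision, the Thom class of $c$ defines an element of
\[ H^1(U, U \setminus c; \IZ_2) \cong H^1(X, X \setminus c; \IZ_2). \]
Its image in $H^1(X;\IZ_2)$ is nonzero on $c'$. This is impossible, because $c'$ is contractible in $X$.

\medskip
\noindent\emph{Step 3: A neighborhood of $x$ embeds in $S^2$.}
Let $V = B(x,r/4)$. Choose a continuous map from the Cantor set onto the compact set $\ov{V}$. Extend it to $[0,1]$ by using minimizing geodesics on the complementary intervals. The image is a Peano continuum $P$ with $V \subset P \subset B(x,r)$. By (\ref{eq:nocut}) and (T3), there is a Peano continuum $C$ without cut points such that $V \subset C \subset P$. By Step 2 and (T2) we can regard $C$ as a subset of $S^2$.

\medskip
\noindent\emph{Step 4: Conclusion.}
We call the components of $S^2 \setminus C$ \emph{holes}. We first show that some neighborhood of $x$ in $S^2$ meets only finitely many holes. Otherwise, by (T4), there are distinct holes $E_j$ which converge to $x$. By Proposition \ref{Prop:structure}(c), the simple closed curve $\partial E_j$ is contractible in $V \subset C$ for large $j$. But this curve separates $E_j$ from $E_{j+1}$, so it is not contractible in $C \subset S^2 \setminus (E_j \cup E_{j+1})$.

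Next, we show that $x$ lies on the boundary of at most one hole. Suppose that $x \in \partial E \cap \partial E'$ for distinct holes $E, E'$. By (T4) and the Schoenflies theorem there is an arc $J \subset E \cup \{x\} \cup E'$ which passes from $E$ through $x$ into $E'$. Using the Schoenflies theorem again, choose a chart around $x$ in which $J$ is a straight line. Every small open half disk with center $x$ and diameter on $J$ meets both $E$ and $E'$. Being connected, it also meets $C$. So $C$ accumulates at $x$ from both sides of $J$, while $C \cap J = \{x\}$. Hence $x$ is a cut point of all small balls around $x$ in $X$, contradicting (\ref{eq:nocut}).

It follows that near $x$ the set $C$ agrees either with $S^2$ or with the complement of a single hole. The latter is a closed disk by the Schoenflies theorem. Since $C$ is a neighborhood of $x$ in $X$, this proves the proposition.
\end{proof}

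\section{Ricci flow with noncollapsed local coverings} \label{sec:RF}
We need two local estimates of Simon and Topping (\cite{ST1}, in the form given in \cite[section 4]{ST2}). They hold for a smooth Ricci flow $(g(t))_{t \in [0,T]}$ on a $3$-manifold, which need not be complete.
\begin{enumerate}[label=(S\arabic*)]
\item Suppose that for all $t$ the ball $B_t(q,1)$ is relatively compact and $\Ric \geq -1$ on it, and that $\vol_0 B_0(q,1) \geq v > 0$. Then $|{\Rm}|(q,t) \leq C_0(v)/t$ for $0 < t \leq \min\{T, \widehat{T}(v)\}$, where $C_0(v) \geq 1$ and $\widehat{T}(v) > 0$.
\item Suppose that $B_0(q,2)$ is relatively compact, and that on this ball $\Ric_{g(0)} \geq -\delta_0$ and $|{\Rm}| \leq c_0/t$, where $\delta_0 > 0$ and $c_0 \geq 1$. Then $\Ric(q,t) \geq -100\delta_0 c_0$ for $t \leq \min\{T, S(c_0,\delta_0)\}$, where $S(c_0,\delta_0) > 0$.
\end{enumerate}
Following \cite[Proposition 4.2]{Bam}, we apply the estimate which requires a volume bound in a covering. Similar smoothing arguments appear in \cite{HKRX} and \cite{HW}.

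\begin{Proposition} \label{Prop:RF}
For all $\rho, v > 0$ there are $\tau > 0$ and $C < \infty$ such that the following holds.

Let $(M,g)$ be a closed $3$-manifold with $\Ric \geq -2$. Assume that for every $q \in M$ there is a connected open set $U \supset B(q,\rho)$ in whose universal cover $\vol B(\td{q},s) \geq v s^3$ for all $s \leq \rho$. Then the Ricci flow $g(t)$ starting from $g$ exists on $[0,\tau)$, and for $0 < t < \tau$
\begin{gather}
 |{\Rm}| \leq C/t, \qquad \Ric \geq -C, \qquad d_0 - C\sqrt{t} \leq d_t \leq e^{Ct} d_0, \label{eq:RF} \\
 d_t \geq \tfrac12 d_0 \min \Big\{ 1, \Big( \frac{d_0^2}{4C^2 t} \Big)^{C} \Big\}. \label{eq:Holder}
\end{gather}
\end{Proposition}
\begin{proof}
Let $C_0 = C_0(v)$ and $\delta_0 = (200C_0)^{-1}$. After enlarging the metric by a factor which depends only on $\rho$ and $v$, we may assume that $\rho \geq 4$ and $\Ric \geq -\delta_0$. Let $T > 0$ be maximal such that the flow exists on $[0,T)$ and satisfies $|{\Rm}| \leq 2C_0/t$. By the distance distortion estimate \cite[Lemma 8.3]{Per}, there is a $\beta = \beta(C_0)$ such that $d_t \geq d_0 - \beta\sqrt{t}$ for $t < T$. Set
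\[ \tau = \min \big\{ \widehat{T}(v), \; S(2C_0,\delta_0), \; \beta^{-2} \big\}. \]

Suppose that $T < \tau$. By (S2) we have $\Ric \geq -1$ on $M \times [0,T)$. Given $q \in M$, lift the flow to $\td{U}$. Since $B_t(q,2) \subset B_0(q,3) \subset U$, the balls $B_t(\td{q},1)$ are relatively compact in $\td{U}$. So (S1) gives $|{\Rm}|(q,t) \leq C_0/t$ for all $q \in M$ and $t < T$. Hence the flow extends beyond $T$, and the bound $2C_0/t$ persists for a short time. This contradicts the choice of $T$.

So $T \geq \tau$, and (\ref{eq:RF}) follows, with the Ricci bound coming from (S2). After increasing $C$, the curvature bound implies $d_t \geq (s/t)^C d_s$ for $0 < s \leq t$. For a given pair of points choose $s = \min\{t, (d_0/2C)^2\}$. Then $d_s \geq \frac12 d_0$, and we obtain (\ref{eq:Holder}).
\end{proof}

\section{Proof of Theorem \ref{Thm:main}} \label{sec:proof}
The last ingredient is the theorem of Shioya and Yamaguchi \cite[Theorem 0.2]{SY}.

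\begin{Proposition} \label{Prop:SY}
Suppose that closed, orientable $3$-manifolds $M_i$ with a uniform lower sectional curvature bound converge to a compact $2$ dimensional Alexandrov space $X'$ without boundary. Then for large $i$ the manifold $M_i$ is a Seifert fibered space over $X'$. The multiplicity of the fiber over a point $z$ is at most $2\pi/L(z)$, where $L(z)$ is the length of the space of directions at $z$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
\emph{Part (a).} If $X$ is not collapsed, we use Proposition \ref{Prop:structure}(a). If it is collapsed and infinitely many $M_i$ are orientable, we use Propositions \ref{Prop:structure}(b) and \ref{Prop:surface}.

In the remaining case, a subsequence of the orientation covers converges to a collapsed limit $X'$, and $X$ is the quotient of $X'$ by an isometric involution, which may be trivial. We have just seen that $X'$ is a manifold of dimension at most $2$, possibly with boundary. Involutions of such manifolds are locally conjugate to linear ones (see \cite{CK}). So $X$ is again a manifold, possibly with boundary.

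\medskip
\emph{Part (b).} Since $\dim X = 2$, the limit is collapsed and $\RR$ is dense in $X$. Let $r$ be the radius from Proposition \ref{Prop:loops}, and set $U_i = B(x_i,r)$. Choose $y \in \RR \cap B(x,r/4)$ and $y_i \to y$, and let $\sigma_i$ be the corresponding loops. For large $i$ we can choose lifts in $\td{U}_i$ with $d(\td{x}_i,\td{y}_i) < r/4$.

We claim that there is an $s \in (0,r/4)$ such that $\vol B(\td{y}_i,s) \geq s^3$ for all large $i$. If not, take $s_j \to 0$. For each $j$ there are then arbitrarily large indices $i_j$ with $\vol B(\td{y}_{i_j},s_j) < s_j^3$. Since $y \in \RR$, we can choose them so large that
\[ (s_j^{-1} M_{i_j}, y_{i_j}) \longrightarrow (\IR^2,0) \qquad \text{and} \qquad s_j^{-1} \ell(\sigma_{i_j}) \longrightarrow 0. \]
Lemma \ref{Lem:unwrap} and Proposition \ref{Prop:local}(c) now give $s_j^{-3} \vol B(\td{y}_{i_j},s_j) \to \frac43\pi$, a contradiction. As $B(\td{y}_i,s) \subset B(\td{x}_i,r/2)$, part (b) holds with $v = s^3$.

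\medskip
\emph{Part (c).} It suffices to show that every subsequence has a further subsequence for which the conclusion holds. For large $i$, the $M_i$ are closed and have bounded diameter.

In the situation of part (b), every $q \in B(x_i,r/10)$ has a lift $\td{q}$ with $B(\td{x}_i,r/2) \subset B(\td{q},3r/5)$. So by Bishop--Gromov comparison there is a $v' > 0$, independent of $i$ and $q$, such that $\vol B(\td{q},s) \geq v's^3$ for all $s \leq r/2$. The space $X$ is covered by finitely many of the balls $B(x,r/20)$. Hence, for large $i$, the $M_i$ satisfy the hypothesis of Proposition \ref{Prop:RF} with constants independent of $i$. Let $g_i(t)$, $t \in [0,\tau)$, be the resulting flows. After rescaling everything by a fixed factor, we may assume that $\Ric_{g_i(t)} \geq -2$.

Fix $t \in (0,\tau)$. By (\ref{eq:RF}), a subsequence of $(M_i,g_i(t))$ converges to a compact Alexandrov space $X_t$. By (\ref{eq:RF}) and (\ref{eq:Holder}), the identity maps $(M_i,g_i) \to (M_i,g_i(t))$ and their inverses are equicontinuous. So they subconverge to a homeomorphism $X \to X_t$. Thus $X_t$ is a $2$ dimensional Alexandrov space without boundary. By Proposition \ref{Prop:SY}, for large $i$ the manifold $M_i$ is Seifert fibered over $X_t \approx X$.

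Finally, assume that $X$ is a Riemannian surface. Choose $\varepsilon > 0$ such that a $2$ dimensional cone with $e \leq \varepsilon$ at its vertex has angle larger than $\pi$. Let $\delta$ be the corresponding constant from Proposition \ref{Prop:epsreg}. Choose $r \leq \delta$ such that $e(\cdot,r/\delta) \leq \frac12\delta^2$ on $X$. By (\ref{eq:RF}) we have $d_{GH}(X,X_t) \to 0$ as $t \to 0$. So if $t$ is small enough, then $e(\cdot,r/\delta) \leq \delta^2$ on $X_t$.

The space $X_t$ is itself a collapsed Ricci limit space of oriented manifolds. Proposition \ref{Prop:epsreg} therefore gives $e(z,s) < \varepsilon$ for all $z \in X_t$ and $s \leq r$. Letting $s \to 0$, we find that $L(z) > \pi$ for all $z \in X_t$. By Proposition \ref{Prop:SY} all fibers have multiplicity $1$, so $M_i$ is a circle bundle over $X$.
\end{proof}

\end{document}
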